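# Parallel Approximate Shortest Paths with Work Independent of the Accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every constant $\gamma>0$, we compute a $(1+\epsilon)$-approximate shortest path tree in an undirected graph with $O(m^{1+\gamma})$ work and $O(m^\gamma/\epsilon)$ depth. The same bounds hold for transshipment. Li's algorithm uses $\tilde O(m/\epsilon^2)$ work and $\tilde O(1/\epsilon^2)$ depth. The best later bounds are $\tilde O(m/\epsilon)$ work and $\tilde O(1/\epsilon)$ depth. We remove the dependence on $\epsilon$ from the work, at the price of a factor $m^\gamma$ in place of the logarithms.

## 1. Introduction

Let $G=(V,E,w)$ be a connected undirected graph with $n$ vertices and $m$ edges. Replace each edge by two opposite arcs, and for $a=(x,y)$ write $\nabla_a\phi=\phi(y)-\phi(x)$. A *flow* is a vector $f\ge0$ on arcs, and $Bf$ is its net inflow. A potential $\phi\in\mathbb R^V$ is *feasible* if $\nabla_a\phi\le w_a$ for all $a$. For a demand $b$ with zero sum, the transshipment optimum is
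$$\operatorname{opt}(b)=\min\{w^Tf: f\ge0,\ Bf=b\}=\max\{b^T\phi:\phi\text{ feasible}\}.$$

**Previous results.** The main bounds for single-source shortest paths are as follows.

| Source | Work | Depth |
|---|---|---|
| Li [1]; see also Andoni–Stein–Zhong [2] | $\tilde O(m/\epsilon^2)$ | $\tilde O(1/\epsilon^2)$ |
| Rozhoň et al. [3], deterministic (depth as reported in [4]) | $\tilde O(m/\epsilon^2)$ | $\tilde O(1/\epsilon^2)$ |
| Grunau–Kyng–Zuzic [4], deterministic | $\tilde O(m/\epsilon)$ | $\tilde O(1/\epsilon)$ |
| Cao–Fineman [5], Rozhoň et al. [6], exact | $\tilde O(m)$ | $n^{1/2+o(1)}$ |
| **This paper** | $O(m^{1+\gamma})$ | $O(m^\gamma/\epsilon)$ |

The first three rows also solve transshipment. Recent algorithms [7, 8] go below depth $\sqrt n$, but with almost-linear work they do so only on non-sparse graphs. Exact transshipment takes $m^{1+o(1)}$ sequential time [9].

**Theorem 1.** Fix $\gamma>0$. Given an undirected graph with nonnegative weights, a source, and $\epsilon\in(0,1]$, a randomized PRAM algorithm computes a $(1+\epsilon)$-approximate shortest path tree with high probability, using $O(m^{1+\gamma})$ work and $O(m^\gamma/\epsilon)$ depth.

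**Theorem 2.** Fix $\gamma>0$. Suppose the weights are polynomially bounded positive integers and $m^{-O(1)}\le\epsilon\le1$. Within the same bounds, one can compute a flow $f$ with $Bf=b$ and a feasible $\phi$ such that $w^Tf\le(1+\epsilon)b^T\phi$.

For $\epsilon=m^{-c}$, with any fixed $c>0$, this improves the work of [4] by almost the full factor $m^c$, with arbitrarily little loss in the depth exponent. On sparse graphs with $c<1/2$, almost-linear work was previously known only at depth about $\sqrt n$. We obtain it at depth about $n^c$. When $1/\epsilon$ is subpolynomial, the bounds of [4] remain better.

Depth $1/\epsilon$ is a natural barrier. Take a DAG with layers $0,\dots,L$ and a source in layer $0$, and forget the directions. A vertex of layer $i$ is at distance $i$ if it was reachable, and at distance at least $i+2$ otherwise. So depth $\epsilon^{-1+\Omega(1)}$ would beat breadth-first search for reachability in such DAGs.

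**Approach.** We maximize a barrier function of $\phi$, controlling each step in two norms. A weighted $\ell_1$ norm bounds the number of edges that need updating. A Lipschitz norm bounds the number of rounds. The main new tool is a sparse change of variables, called a *chart*, that approximately diagonalizes both norms at once and can be patched locally after edge insertions.

Several ideas are borrowed:

- Charging updates to progress, and rebuilding after failure, come from Chen et al. [9] and its dual version [10].
- Stacking static sparsifiers comes from [11].
- Length-constrained expander hierarchies come from [12].
- Partitions of unity are used as in [3, 13], and box-constrained steps as in [14].

## 2. Conventions and cited tools

We use the work–depth model with unit-cost real arithmetic, including exponentials. Throughout, $m$ is the size of the original graph and is sufficiently large. The notation $\tilde O$ hides powers of $\log m$, whose exponents may depend on fixed constants. A subroutine has *overhead* $X$ if its depth is at most $X$ and its work is at most $X$ times its input size.

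All auxiliary graphs have size, lengths and capacity ratio $m^{O(1)}$. We pad small inputs to size $m^\eta$, for a small constant $\eta>0$, so that the cited results apply and succeed with high probability in $m$. The overheads below include this padding.

An *instance* $I$ is a vertex set with two multisets of edges: *capacity edges* with capacities $u_e>0$, and *length edges* with positive integer lengths $\ell_e$. Fix $D=n\max_e w_e$ and define
$$C_I(z)=\sum_{\text{capacity }e}u_e|\nabla_ez|,\qquad \operatorname{Lip}_I(z)=\max_{\text{length }e}\frac{|\nabla_ez|}{\ell_e},\qquad L_I(z)=\max\Big\{\operatorname{Lip}_I(z),\frac{\|z\|_\infty}{D}\Big\}.$$
Here $z$ is first restricted to the vertices of $I$. A *forest instance* is one whose capacity edges form a rooted forest of height at most $\tau=O(\log m)$, with capacities that are powers of two.

**Tool A (tree congestion approximators [15]).** For any constant $\eta>0$, with overhead $m^\eta$, the capacity edges of $I$ can be replaced by a forest whose leaves are $V(I)$. This gives a forest instance $T$ of size $\tilde O(|I|)$ such that:

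- $C_I(z)\le C_T(z)$ for all $z$;
- every $\Delta$ on $V(I)$ has an extension $z$ with $C_T(z)\le\tilde O(1)C_I(\Delta)$ and $\|z\|_\infty\le\|\Delta\|_\infty$.

Indeed, [15] gives for each component a tree of logarithmic height on which the optimal congestion of every demand is at most that in the graph, and at least a $1/\tilde O(1)$ fraction of it. The two inequalities are the LP duals of these statements. Clamp $z$ to the range of $\Delta$, and round the capacities up.

**Tool B (length-constrained expander decomposition [16, Theorem 1.1]).** For every constant $\eta>0$ there is an integer $s$ with the following property. Let $\Gamma$ have positive integer lengths and capacities, and integer vertex weights $a\ge0$. Let $h\ge1$ be an integer, $\alpha>0$ and $\rho=sh$.

A *cut* is a map $t:E(\Gamma)\to\{0,\dots,\rho\}$. Its size is $|t|=\rho^{-1}\sum_eu_et(e)$, and $\Gamma+t$ denotes $\Gamma$ with lengths increased by $t$. With overhead $m^\eta h^{O(1)}$, where the exponent of $h$ is absolute, one can find a cut $t$ with $|t|\le m^\eta\alpha\|a\|_1$ such that the following holds.

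> Let $\mathcal D$ be a multiset of vertex pairs, each at distance at most $h$ in $\Gamma+t$, in which each $x$ occurs at most $a(x)$ times. If a cut $t'$ puts all these pairs at distance greater than $\rho$ in $\Gamma+t+t'$, then $|t'|\ge\alpha|\mathcal D|$.

**Tool C (padded partitions [17]).** Given a graph with nonnegative integer lengths and an integer $K\ge1$, one can find with overhead $\tilde O(K)$ a family of $p=O(\log m)$ partitions into *cells*. Each cell has diameter at most an integer $R=O(K\log m)$, and every ball of radius $K$ lies in some cell. (Contract the zero-length edges and repeat exponential-shift clustering.)

**Tool D (rounding [3, Theorem 1.3]).** With overhead $\tilde O(1)$, a flow for a single-source demand can be replaced by one that is supported on a tree and costs no more.

## 3. Passing to a coarser length scale

**Lemma 3.** Fix $\eta>0$. Let $T$ be a forest instance whose lengths are multiples of $\ell_0$, and let $K\ge2$ be an integer. With overhead $m^\eta K^{O(1)}$ one can compute:

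- an instance $I'$ of size $\tilde O(|T|)$ whose lengths are multiples of $K\ell_0$;
- a row-stochastic matrix $P\in\mathbb R^{V(T)\times V(I')}$ with $\tilde O(1)$ nonzeros per row.

They have the following properties.

(a) For all $z$, $\ C_T(Pz)\le C_{I'}(z)$ and $\operatorname{Lip}_T(Pz)\le\tilde O(1)\operatorname{Lip}_{I'}(z)$.

(b) If $\operatorname{Lip}_T(\Delta)\le A$ with $A>0$, there is a $z$ with
$$\|z\|_\infty\le\|\Delta\|_\infty,\qquad C_{I'}(z)\le m^\eta C_T(\Delta),\qquad \operatorname{Lip}_{I'}(z)\le\tilde O(A),$$
and $|z(v)-\Delta(x)|\le\tilde O(AK\ell_0)$ whenever $P(x,v)>0$.

*Proof.* By scaling, take $\ell_0=A=1$. Take $p$ and $R$ from Tool C and put $h=R+2\tau(R+1)$. We use Tool B with constant $\eta/3$ and $\alpha=\frac12m^{-2\eta/3}$. Then $R<\rho=\tilde O(K)$. Scale the capacities to be multiples of $\rho$.

**A hierarchy of metrics.** Let $t_0=\rho$ on the forest edges. Given $t_j$, define integer weights
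$$a_{j+1}(x)=\rho^{-1}\sum_{\text{forest }e\ni x}u_et_j(e).$$
Let $\Gamma$ contain the forest edges, given length $1$, and the length edges, given capacity $\rho\|a_1\|_1+1$. For $j\ge1$, let $t_j$ be the cut returned by Tool B for $(\Gamma,a_j)$.

Inductively $|t_j|\le\|a_1\|_1$, so $t_j$ vanishes on length edges, and
$$\|a_{j+1}\|_1=2|t_j|\le m^{-\eta/3}\|a_j\|_1.$$
Hence $t_J=0$ for some $1\le J=O(1)$.

For $0\le j\le J$, let $\operatorname{dist}_j$ be the distance when forest edges have length $t_j$ and length edges keep their lengths. Apply Tool C to obtain the *level-$j$ cells*. Two vertices in one cell are joined by a simple path of $\operatorname{dist}_j$-length at most $R$.

- For $j=0$, this path uses only length edges, because $\rho>R$.
- For $j\ge1$, it has at most $R$ length edges, and hence at most $2\tau(R+1)$ forest edges. So its length in $\Gamma+t_j$ is at most $h$.

**Construction.** For a level-$j$ cell $S$, put $q_x(S)=\min\{K,\operatorname{dist}_j(x,V(T)\setminus S)\}$. Breadth-first search to distance $K$, with zero-length edges contracted, computes these values. Each is $1$-Lipschitz in $x$. For fixed $x$ and $j$, at most $p$ of them are nonzero, and their sum is at least $K$. Normalizing gives a distribution $\pi_x^j$ on the level-$j$ cells containing $x$. Its total variation distance satisfies
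$$\operatorname{TV}(\pi^j_x,\pi^j_y)\le 2p\operatorname{dist}_j(x,y)/K.\tag{1}$$

Let row $P_x$ be the product distribution $\pi^0_x\otimes\dots\otimes\pi^J_x$. The vertices of $I'$ are the tuples $(S_0,\dots,S_J)$ in the supports of these rows. Its edges are as follows.

- For each forest edge $e=xy$, couple $P_x$ and $P_y$ by independent maximal couplings of their coordinates. For each outcome $(v,v')$ with $v\ne v'$, add a capacity edge $vv'$ of capacity $u_e\Pr[(v,v')]$.
- For each length edge $xy$, join every $v\in\operatorname{supp}P_x$ to every $v'\in\operatorname{supp}P_y$. Use the length $\ell_{xy}$ rounded up to a multiple of $K$.

The coupling probabilities can be chosen with denominators at most $(pK)^{2J+2}$, so the capacity ratio stays polynomial. The size and overhead bounds follow from $J=O(1)$.

**Proof of (a).** The first inequality is Jensen's inequality for the couplings. For a length edge $xy$ of length $\ell$, (1) gives
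$$|Pz(x)-Pz(y)|\le\min\{1,\,2p(J+1)\ell/K\}\,(\ell+K)\operatorname{Lip}_{I'}(z)\le\tilde O(\ell)\operatorname{Lip}_{I'}(z).$$

**Proof of (b).** For a cell $S$ of level $j\ge1$, let $\operatorname{med}(S)\in\Delta(S)$ be an $a_j$-weighted median of $\Delta$ on $S$. At level $0$, or if $S$ has weight zero, take any value in $\Delta(S)$. Call $x$ *$j$-bad* if some level-$j$ cell $S\ni x$ has $|\Delta(x)-\operatorname{med}(S)|>\rho$. No vertex is $0$-bad. For $j\ge1$ we claim that
$$a_j(\{j\text{-bad vertices}\})\le\frac{2p\,C_T(\Delta)}{\alpha\rho}.\tag{2}$$

Fix one of the $p$ partitions. In each cell, pair every unit of weight lying more than $\rho$ above the median with a distinct unit lying at or below it. These pairs are within distance $h$ in $\Gamma+t_j$.

Put $t'(e)=\min\{\rho,\lfloor|\nabla_e\Delta|\rfloor\}$ on forest edges, and $t'=0$ elsewhere. In $\Gamma+t_j+t'$, every edge has length at least $|\nabla_e\Delta|$ or greater than $\rho$. So all the pairs are at distance greater than $\rho$. By Tool B, there are at most $|t'|/\alpha\le C_T(\Delta)/(\alpha\rho)$ pairs. The same argument applies below the median, and summing over partitions proves (2).

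For $v=(S_0,\dots,S_J)$, set $\zeta_0=\operatorname{med}(S_0)$ and
$$\zeta_j=\begin{cases}\operatorname{med}(S_j)&\text{if }|\operatorname{med}(S_j)-\zeta_{j-1}|\le2^j\rho,\\ \zeta_{j-1}&\text{otherwise.}\end{cases}$$
Define $z(v)=\zeta_J$. If $P(x,v)>0$, induction gives
$$|\zeta_j-\Delta(x)|\le(2^{j+1}-1)\rho.\tag{3}$$
All values of $z$ are values of $\Delta$, and all new lengths are at least $K$. So (3) proves everything in (b) except the bound on $C_{I'}$. It also shows that $\zeta_j=\operatorname{med}(S_j)$ whenever $x$ is not $j$-bad.

Consider a forest edge $e=xy$ and a coupled outcome $v\ne v'$. Let $j$ be the last coordinate in which they differ. Since $t_J=0$, (1) gives $j<J$.

If neither $x$ nor $y$ is $(j+1)$-bad, the two recursions agree from index $j+1$ onward, so $z(v)=z(v')$. In every case, $|z(v)-z(v')|\le|\nabla_e\Delta|+2^{J+2}\rho$. Coordinate $j$ differs with probability at most $2p\,t_j(e)/K$. Therefore
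$$C_{I'}(z)\le C_T(\Delta)+2^{J+2}\rho\cdot\frac{2p\rho}{K}\sum_{j=1}^{J}a_j(\{j\text{-bad vertices}\}).$$
By (2), this is at most $\tilde O(1/\alpha)C_T(\Delta)\le m^\eta C_T(\Delta)$. ∎

## 4. Charts

A *chart of quality $Q$* for an instance $I$ consists of the following data.

- An instance $H$ on a set $W\supseteq V(I)$, without parallel edges, with an acyclic orientation. The *cone* of a vertex is the set of vertices it reaches, including itself. Every cone has size at most $Q$. A set is *closed* if it contains the cones of its members.
- For each $\nu\in W$, weights $u_\nu\ge0$ and $h_\nu>0$, and a *coordinate* $c_\nu(z)$. The coordinate is $z(\nu)$ plus a linear combination of the values of $z$ on the rest of the cone of $\nu$.

Write $\|c\|_u=\sum_\nu u_\nu|c_\nu|$ and $\|c\|_h=\max_\nu|c_\nu|/h_\nu$. We require three properties.

**(C1)** For all $z$, $\ C_I(z)\le Q\|c(z)\|_u$ and $L_I(z)\le Q\|c(z)\|_h$.

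**(C2)** For all $z$ and closed $X$, $\ \|c(z)|_X\|_u\le Q\,C_{H[X]}(z)$ and $\|c(z)|_X\|_h\le Q\,L_{H[X]}(z)$.

**(C3)** Every $\Delta$ on $V(I)$ has an extension $z$ to $W$ with $C_H(z)\le Q\,C_I(\Delta)$ and $L_H(z)\le Q\,L_I(\Delta)$.

The map $z\mapsto c(z)$ is triangular and invertible. The value $z(x)$ depends only on the coordinates in the cone of $x$, and its expansion in them takes $Q^{O(1)}$ work to compute.

### 4.1 Construction

**Lemma 4.** For every constant $\eta>0$, a chart of quality $m^\eta$ for $I$ can be computed with overhead $m^\eta$. No edge of its orientation enters $V(I)$.

*Proof.* Let $\eta'$ be a small absolute multiple of $\eta$, and put $K=\lceil m^{\eta'}\rceil$. Let $d=O(1)$ be least with $K^d\ge D$.

Start from $I_0=I$. For $i\le d$, apply Tool A to $I_i$, obtaining $T_i$ on a vertex set $W_i$. For $i<d$, apply Lemma 3 to $T_i$ with $\ell_0=K^i$ and constant $\eta'/(d+1)$, obtaining $P_i$ and $I_{i+1}$.

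Let $W$ be the disjoint union of the $W_i$. The capacity edges of $H$ are all the forest edges, oriented from child to parent. Whenever $P_i(\nu,v)>0$, add a length edge $\nu\to v$ of length $K^{i+1}$. Cones have size $\tilde O(1)$, and no edge enters $V(I)$.

Write $z_i=z|_{W_i}$. Put $y_i=z_i-P_iz_{i+1}$ for $i<d$, and $y_d=z_d$. For $\nu\in W_i$, set $h_\nu=K^i$ and define:

- if $\nu$ has parent $\nu'$, then $c_\nu=y_i(\nu)-y_i(\nu')$ and $u_\nu$ is the capacity of $\nu\nu'$;
- if $\nu$ is a root, then $c_\nu=y_i(\nu)$ and $u_\nu=0$.

Thus $\|c\|_u=\sum_iC_{T_i}(y_i)$. Lemma 3(a) and Tool A give
$$C_{T_i}(P_iz_{i+1})\le C_{T_{i+1}}(z_{i+1}).\tag{4}$$

*(C1).* By (4), $C_{T_i}(z_i)\le C_{T_i}(y_i)+C_{T_{i+1}}(z_{i+1})$. Hence $C_I(z)\le\|c\|_u$.

If $\|c\|_h\le1$, then $\|y_i\|_\infty\le(\tau+1)K^i$, so $\|z\|_\infty\le\tilde O(KD)$. All lengths in $T_i$ are at least $K^i$, so $\operatorname{Lip}_{T_i}(y_i)\le2(\tau+1)$. Applying Lemma 3(a) at each of the $d$ scales gives $\operatorname{Lip}_I(z)\le\tilde O(1)$.

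*(C2).* Coordinates in $X$ depend only on $z|_X$. Redefine $z$ outside $X$ as its value at the nearest forest ancestor in $X$, or as $0$ if there is none. Then $C_H(z)=C_{H[X]}(z)$, and (4) gives $\|c\|_u\le2C_H(z)$.

For $\nu\in X\cap W_i$ we have $|y_i(\nu)|\le K^{i+1}L_{H[X]}(z)$. This follows from the length edges when $i<d$, and from $D\le K^d$ when $i=d$. Hence $\|c|_X\|_h\le2K\,L_{H[X]}(z)$.

*(C3).* Extend $\Delta$ by alternating Tool A and Lemma 3(b). The result has $C_H(z)\le\tilde O(m^{\eta'})C_I(\Delta)$ and $L_H(z)\le\tilde O(1)L_I(\Delta)$. ∎

### 4.2 Inserting edges

**Lemma 5.** Let $(H,W,c)$ be a chart of quality $Q$ for $I$, and let $N$ be a batch of new capacity edges. Let $X$ be the union of the cones of their endpoints. Let $(H',W',c')$ be a chart of quality $Q'$ for $I'=H[X]+N$ from Lemma 4, with $W\cap W'=X$.

Then $H+H'$, with the old coordinates and weights on $W\setminus X$ and the new ones on $W'$, is a chart of quality $2Q^2Q'$ for $I+N$.

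*Proof.* Every edge of $H'$ has its head outside $W$. So the union is acyclic, has no parallel edges, and has cones of size at most $QQ'$.

The old (C1) and (C2) give
$$C_{I+N}(z)\le Q\|c|_{W\setminus X}\|_u+Q^2C_{I'}(z),$$
and the new (C1) gives $C_{I'}(z)\le Q'\|c'\|_u$. The same argument with maxima handles $L$. This proves (C1).

A closed set meets $W$ in a closed set of $H$, and meets $W'$ in a closed set of $H'$. This proves (C2).

For (C3), first extend $\Delta$ to $z$ on $W$. Then $C_{I'}(z)\le Q\,C_{I+N}(\Delta)$ and $L_{I'}(z)\le Q\,L_I(\Delta)$. Now extend $z|_X$ to $W'$. ∎

### 4.3 The data structure

Fix an integer constant $k\ge1$. We keep a stack of batches $N_0,N_1,\dots$, with at most $k+1$ batches. The current instance $I$ has these batches as its capacity edges, and the edges of $G$ as its length edges.

The chart $\mathcal F_0$ comes from Lemma 4. For $j\ge1$, the chart $\mathcal F_j$ comes from $\mathcal F_{j-1}$ by Lemma 5, with closed set $X_j$, and is stored as a patch. Since $k$ is constant, we may take all qualities and construction overheads to be at most $Q=m^\eta$, for any constant $\eta>0$.

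From now on, $Q_*$ denotes $Q^{O(1)}$ with an exponent depending **only on $k$**. Logarithmic factors are absorbed into $Q_*$.

We maintain a potential $\phi$ and a demand $g$ on $V$. We also maintain the numbers $\hat g_\nu$ defined by $g^T(z|_V)=\sum_\nu\hat g_\nu c_\nu(z)$ in the top chart. For a coordinate vector $c$, let $\psi(c)\in\mathbb R^V$ be the restriction of the $z$ with those coordinates.

**Lemma 6.** Each of the following operations has depth $Q_*$.

1. Push or pop a batch $N$, with work $Q_*(|N|+1)$, or $Q_*(m+|N|)$ for $N_0$.
2. Read $\phi$, or change $g$, on a set of vertices, with work $Q_*$ per vertex.
3. Add $\psi(c)$ to $\phi$, with work $Q_*|\operatorname{supp}c|$.
4. List the capacity edges of $I$ with $u_e|\nabla_e\psi(c)|\ge\vartheta$, with work $Q_*(|\operatorname{supp}c|+\|c\|_u/\vartheta)$.

*Proof.* Store the top coordinates of some extension $z$ of $\phi$. On a push, evaluate $z$ on $X_j$, extend it by zero to the new vertices, and compute the new coordinates. On a pop, evaluate $z$ on $X_j$ and recompute the old coordinates there. All other coordinates are unchanged.

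Maintain $\hat g$ for every chart on the stack. On a push, the form $\sum_{\nu\in X_j}\hat g_\nu c_\nu$ depends only on $z|_{X_j}$, and we rewrite it in the new coordinates. Reading $\phi(x)$ or changing $g(x)$ involves only the cones of $x$. This proves items 1–3.

For item 4, define the *rows of level $j$* to be the linear forms
$$u_e\nabla_ez\quad(e\in N_j),\qquad u_\nu c_\nu(z)\quad(\nu\in X_j).$$
The second kind uses the weights and coordinates of $\mathcal F_{j-1}$, and is absent for $j=0$.

Put $q=Q^2$. Each row involves at most $q$ of the coordinates created at level $j$. By (C2) and (C1), the absolute values of the rows sum to at most $q$ times the $u$-norm of those coordinates. Hence column $\nu$ has absolute sum at most $qu_\nu$. Also, passing from $\mathcal F_j$ to $\mathcal F_{j-1}$ increases $\|c\|_u$ by a factor at most $q$. Sort each column by magnitude when it is built.

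Put $\vartheta_j=\vartheta q^{-2j}$ and descend through the stack. Suppose we know the coordinates of $\mathcal F_j$ with $u_\nu|c_\nu|\ge\vartheta_{j+1}$, together with their values. A row of magnitude at least $\vartheta_j$ has a term of magnitude at least $\vartheta_j/q$. That term belongs to a known coordinate.

There are at most $Q_*\|c\|_u/\vartheta$ such terms, and binary search in the columns finds them. Evaluate the corresponding rows exactly through their cones. This finds the required edges of $N_j$ and the coordinates needed for level $j-1$. ∎

## 5. One phase of the solver

Normalize $b$ so that $\frac12\le\operatorname{opt}\le1$, where $\operatorname{opt}=\operatorname{opt}(b)$. Put $M=2m$ and $\lambda=10\ln(M/\epsilon)$. We take $\eta$ small enough, depending on $k$, that every $Q_*$ below is at most $M$.

**Proposition 7.** Let $\epsilon/200\le\lambda\delta\le1/6$. Given a feasible $\phi_0$ with $b^T\phi_0\ge\operatorname{opt}-6\lambda\delta$, one can compute a feasible $\phi'$ and a flow $f'$ such that
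$$b^T\phi'\ge\operatorname{opt}-3\lambda\delta,$$
$$w^Tf'+\operatorname{opt}(b-Bf')\le\operatorname{opt}+3\lambda\delta,\qquad \operatorname{opt}(b-Bf')\le\tfrac34\operatorname{opt}.$$
The failure probability is at most $m^{-2}$. Up to the first failure, the depth is $Q_*/\delta$ and the expected work is $Q_*M^{1+1/k}$.

The rest of this section proves the proposition.

### 5.1 The barrier

Put $\mu=\delta/M$, $\ s_a=w_a-\nabla_a\phi$ and $\sigma_a=s_a/w_a$. Define
$$\Lambda(\sigma)=\begin{cases}\ln\sigma&\sigma\ge\delta,\\ \ln\delta+1-e^{1-\sigma/\delta}&\sigma\le\delta,\end{cases}\qquad \Phi(\phi)=b^T\phi+\mu\sum_a\Lambda(\sigma_a).$$
Then $\Lambda$ is concave and continuously differentiable. The gradient of $\Phi$ is $b-Bf$, where $f_a=\mu\Lambda'(\sigma_a)/w_a>0$.

Let $d_a=w_a\max\{\sigma_a,\delta\}$. Direct calculation gives
$$f_as_a\le\mu,\qquad d_a\ge\delta w_a,\qquad d_a\ge\mu/f_a.\tag{5}$$
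Since $(\ln\Lambda')'=-1/\max\{\sigma,\delta\}$, for $\theta\le\frac12$ we also have:
$$\text{changing }s_a\text{ by at most }\theta d_a\text{ changes }\ln f_a\text{ by at most }2\theta.\tag{6}$$

We start at $\phi=(1-\delta)\phi_0$. There every $\sigma_a\ge\delta$, so
$$\Phi\ge\operatorname{opt}-6\lambda\delta-\delta-\delta\ln(1/\delta)\ge\operatorname{opt}-7\lambda\delta.$$

**Lemma 8.** If $\Phi(\phi)\ge\operatorname{opt}-7\lambda\delta$, then $\phi/(1+\lambda\delta)$ is feasible, and $\Phi(\phi)\le b^T\phi\le\operatorname{opt}+\lambda\delta$. Moreover, $m^{-O(1)}\le f_a\le m^{O(1)}$ for every arc.

*Proof.* Opposite arcs satisfy $\sigma_a+\sigma_{\bar a}=2$. So their $\Lambda$-values sum to at most $2\Lambda(1)=0$, and $\Phi\le b^T\phi$.

Suppose $\min_a\sigma_a=-t<0$. Then $b^T\phi\le(1+t)\operatorname{opt}\le\operatorname{opt}+t$. The extreme pair of arcs contributes at most $\mu(2+t-e^{t/\delta})$ to $\Phi$. With $x=t/\delta$, the hypothesis gives $e^x\le M(2x+7\lambda)+2$, which forces $x\le\lambda$.

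Thus $-\lambda\delta\le\sigma_a\le3$ for all $a$, and the remaining claims follow. ∎

### 5.2 The algorithm

Set
$$\kappa=\frac1{32(k+1)^2Q^2},\qquad\theta=\frac{\kappa}{10Q},\qquad\xi=\frac{\theta}{5Q^2}.$$
We store a flow $\tilde f$, initially equal to $f$, and maintain $g=b-B\tilde f$. To *refresh* an arc is to reset $\tilde f_a$ to the current $f_a$.

Call a top coordinate $\nu$ *violated* if $|\hat g_\nu|>\kappa u_\nu$. If $u_\nu=0$, then (C1) makes its basis function constant on $V$, so $\hat g_\nu=0$. Thus violated coordinates have $u_\nu>0$. For these, put
$$\omega_\nu=\delta h_\nu+\mu/u_\nu,\qquad\mathcal V=\sum_{\nu\text{ violated}}|\hat g_\nu|\,\omega_\nu.$$
A balanced tree with parallel batch updates maintains the violated set and $\mathcal V$.

**Step.**

1. If $\mathcal V\le\delta^2/Q^2$, return *stalled*.
2. Put $c_\nu=\xi\operatorname{sign}(\hat g_\nu)\omega_\nu$ on violated coordinates, and $c_\nu=0$ elsewhere. Add $\psi=\psi(c)$ to $\phi$.
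3. Draw $U$ uniformly from $\{1,\dots,M^2\}/M^2$. List the capacity edges with $u_e|\nabla_e\psi|\ge U\theta\mu/\lambda$, and refresh the corresponding arcs. Return *done*.

A Step that returns *done* is a *move*. Its *weight* is $1+Q\|c\|_u/\mu$ plus the number of arcs it refreshes.

Put $W_j=M^{1-j/k}$, and let $r$ be a sufficiently large multiple of $\log m$. Run$(k+1)$ means Step.

**Run$(j)$, for $0\le j\le k$.** Repeat the following $r$ times, and then return *stalled*.

1. Push a batch $N_j$, with the current $\tilde f$ as capacities. For $j=0$ it contains all arcs. For $j\ge1$ it contains the arcs refreshed since the current $N_{j-1}$ was pushed.
2. Call Run$(j+1)$ repeatedly until it returns *stalled*. After each call, check the total weight of the moves made during this call of Run$(j)$. If it is at least $W_j$, pop $N_j$ and return *done* immediately.
3. Pop $N_j$.

The phase calls Run$(0)$ until it returns *stalled*. It outputs $\phi'=\phi/(1+\lambda\delta)$ and $f'=\tilde f/2$.

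The schedule has three immediate properties.

**(S1)** At each Step, $I$ contains a copy of every arc $a$ with capacity equal to the current $\tilde f_a$. Indeed, $W_k=1$, so $N_k$ was pushed after the last move. The first batch on the stack pushed after the last refresh of $a$ contains $a$.

**(S2)** At each Step, the moves since the current $N_0$ was pushed have total weight at most $\sum_jW_j\le(k+1)M$.

**(S3)** For $j\ge1$, $\ |N_j|\le W_{j-1}+W_j\le2W_{j-1}$.

### 5.3 Work and depth

Call a state *accurate* if, for every arc $a$, the sum of $|\nabla_a\psi|$ over the moves since its last refresh is at most $\theta\mu/\tilde f_a$. By (5) and (6), this implies $|\ln(f_a/\tilde f_a)|\le2\theta$. Reaching an inaccurate state after a move counts as a failure.

**Lemma 9.** A move from an accurate state increases $\Phi$ by at least $\xi\mathcal V/2\ge\kappa\|c\|_u/2$.

*Proof.* Split $c$ according to the two terms of $\omega_\nu$. By (C1), the first part changes $s_a$ by at most $\xi Q\delta w_a$.

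At most $2Q$ coordinates affect $a$. By (C1) and (S1), each contributes at most $\xi Q\mu/\tilde f_a$ through the second part. Using (5) and $f_a\le2\tilde f_a$, we get
$$|\nabla_a\psi|\le5Q^2\xi d_a=\theta d_a.$$
By (6), $|f_a-\tilde f_a|\le(e^{4\theta}-1)\tilde f_a\le5\theta\tilde f_a$ along the whole segment from $\phi$ to $\phi+\psi$. So the gain is at least
$$g^T\psi-5\theta C_I(\psi)\ge\xi\mathcal V-\tfrac\kappa2\|c\|_u.$$
Finally, $\kappa\|c\|_u\le\xi\mathcal V$, because $c$ is supported on violated coordinates. ∎

Until a failure, Lemma 8 therefore applies to every iterate, and the total gain is at most $8\lambda\delta$. Every move gains at least $\xi\delta^2/(2Q^2)$. Every nonzero $c_\nu$ contributes at least $\xi\mu$ to $\|c\|_u$. If $S$ is the number of moves, it follows that
$$S\le Q_*/\delta,\qquad S\le\sum_{\text{moves}}\big(|\operatorname{supp}c|+\|c\|_u/\mu\big)\le Q_*M\le M^2.\tag{7}$$

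**Failure probability.** Fix an arc $a$ and a starting time. For each move put $x=\lambda\tilde f_a|\nabla_a\psi|/(\theta\mu)$, which is determined before $U$ is drawn. By (S1), the conditional probability that $a$ is not refreshed is at most $e^{-x+M^{-2}}$. Hence
$$\mathbf 1[a\text{ not yet refreshed}]\cdot\exp\Big(\sum(x-M^{-2})\Big)$$
is a supermartingale. Within $M^2$ moves, $\sum x$ exceeds $\lambda$ without a refresh with probability at most $e^{1-\lambda}$. A union bound over arcs and starting times gives $O(M^{-7})$. The chart constructions use fresh randomness and also succeed with high probability.

**Cost of moves.** We have $\mathbb E[1/U]=O(\log M)$. By Lemma 6 and (7), the moves take expected total work $Q_*M$. Their total weight $Z$ also satisfies $\mathbb EZ\le Q_*M$.

**Cost of rebuilding.** At most $\min\{S,Z/W_j\}$ calls of Run$(j)$ return *done*. Each call has at most $r$ children that return *stalled*. By induction, the number of calls of Run$(j)$ is
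$$O(r^j)\big(1+\min\{S,Z/W_j\}\big).$$
Each call makes at most $r$ pushes and pops. By (S3), their total work is $Q_*(M+ZM^{1/k})$. The total depth is $Q_*(1+S)\le Q_*/\delta$. These are the bounds in Proposition 7.

### 5.4 Correctness

Consider a Step that stalls, and any $\Delta\in\mathbb R^V$. Since $g$ sums to zero, we may shift $\Delta$ so that $L_I(\Delta)=\operatorname{Lip}_I(\Delta)$. Extend it by (C3), and let $c$ be the coordinates of the extension. Separating the violated coordinates and using (C2) gives
$$g^T\Delta\le\kappa\|c\|_u+\frac{\mathcal V}{\delta}\|c\|_h\le\frac{C_I(\Delta)}{32(k+1)^2}+\delta\operatorname{Lip}_I(\Delta).\tag{8}$$

Fix **any** feasible potential $\phi^\circ$, with slacks $s^\circ\ge0$. Define
$$Y=\sum_a\tilde f_a|s^\circ_a-s_a|,\qquad\beta=\operatorname{opt}-b^T\phi^\circ+2\lambda\delta.$$
Here $Y$ depends on the current state. Let $Y_j$ be its value when the current $N_j$ was pushed.

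Apply (8) to $\Delta=\phi^\circ-\phi$, which is $3$-Lipschitz. Each move has $C_I(\psi)$ at most $\mu$ times its weight. So by (S2), batch $N_j$ contributes at most $Y_j+(k+1)\delta$ to $C_I(\Delta)$. Therefore
$$g^T\Delta\le\tfrac1{32}\max_jY_j+4\delta.$$

On the other hand, (5) and accuracy give $\sum_a\tilde f_a\max\{s_a,0\}\le2\delta$. Also $s^\circ_a-s_a\ge|s^\circ_a-s_a|-2\max\{s_a,0\}$. Hence
$$g^T\Delta=b^T(\phi^\circ-\phi)+\sum_a\tilde f_a(s^\circ_a-s_a)\ge b^T(\phi^\circ-\phi)+Y-4\delta.$$
Every stalled Step thus satisfies
$$Y+b^T(\phi^\circ-\phi)\le\tfrac1{32}\max_jY_j+8\delta.\tag{9}$$

**Lemma 10.** At the last Step of the phase, $Y,Y_0,\dots,Y_k\le2\beta$.

*Proof.* Put $A_j=\max\{2\beta,\frac12\max_{i<j}Y_i\}$, with $A_0=2\beta$. We show by downward induction that $Y\le A_j$ whenever Run$(j)$ returns *stalled*, and also when it makes its $r$-th push.

For $j=k+1$, (9) and Lemma 8 give $Y\le\beta+\frac1{32}\max_iY_i\le A_{k+1}$.

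For $j\le k$, the value $A_j$ is fixed during the call. By the induction hypothesis, each completed repetition takes $Y$ from $Y_j$ to at most $\max\{A_j,Y_j/2\}$. We always have $Y\le m^{O(1)}$ and $\beta\ge m^{-O(1)}$. So $r-1$ repetitions bring $Y$ down to at most $A_j$, and the last repetition preserves this bound.

At the last Step, every active call is in its $r$-th repetition. Thus $Y_j\le A_j$ for all $j$. Induction from $j=0$ gives $Y_j\le2\beta$, and then $Y\le A_{k+1}=2\beta$. ∎

The execution does not depend on $\phi^\circ$, so Lemma 10 holds for all feasible $\phi^\circ$ at once. We use it three times.

**The potential.** Take $\phi^\circ$ optimal, so that $\beta=2\lambda\delta$. Then (9) gives
$$\operatorname{opt}-b^T\phi\le\lambda\delta/8+8\delta\le2\lambda\delta.$$
By Lemma 8, $\phi'$ is feasible, and $b^T\phi'\ge\operatorname{opt}-3\lambda\delta$.

**The cost of the flow.** For every feasible $\phi^\circ$, we have $\sum_a\tilde f_as^\circ_a\le Y+2\delta\le2\beta+2\delta$. Hence
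$$w^Tf'+(b-Bf')^T\phi^\circ=b^T\phi^\circ+\tfrac12\sum_a\tilde f_as^\circ_a\le\operatorname{opt}+3\lambda\delta.$$
Maximizing over $\phi^\circ$ gives $w^Tf'+\operatorname{opt}(b-Bf')\le\operatorname{opt}+3\lambda\delta$.

**The remaining demand.** Take $\phi^\circ=0$, so that $s^\circ=w$. When each batch of the final stack was pushed, $w^T\tilde f\le2\beta+2\delta\le4$. Thus $C_I(\Delta)\le4(k+1)$ for every feasible $\Delta$. By (8),
$$\operatorname{opt}(g)\le\tfrac18+\delta\le\tfrac12\operatorname{opt}.$$
Since $b-Bf'=(b+g)/2$, we get $\operatorname{opt}(b-Bf')\le\frac34\operatorname{opt}$. This proves Proposition 7. ∎

## 6. Proofs of the theorems

**Proof of Theorem 2.** The case $b=0$ is trivial. Otherwise, normalize $b$ using a $2$-approximation from [1, Theorem 1.2].

Start with $\phi_0=0$ and $\delta=1/(6\lambda)$. Apply Proposition 7 repeatedly, halving $\delta$ each time. The output potential of one phase is a valid input for the next. End with the first phase having $\lambda\delta\le\epsilon/100$. It gives
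$$b^T\phi'\ge(1-0.06\epsilon)\operatorname{opt}(b),$$
$$w^Tf'+\operatorname{opt}(b-Bf')\le(1+0.06\epsilon)\operatorname{opt}(b),\qquad \operatorname{opt}(b-Bf')\le\tfrac34\operatorname{opt}(b).$$

Keep $\phi'$. Repeat the whole procedure on the remaining demand $O(\log(n/\epsilon))$ times, adding up the flows. Their costs telescope to at most
$$\Big(1+0.06\epsilon\sum_{i\ge0}(3/4)^i\Big)\operatorname{opt}(b)=(1+0.24\epsilon)\operatorname{opt}(b).$$
Route the final remainder on a minimum spanning tree. The tree has stretch at most $n$, so this costs at most $0.01\epsilon\operatorname{opt}(b)$. The resulting flow satisfies $Bf=b$ and $w^Tf\le(1+\epsilon)b^T\phi'$.

There are $O(\log^2m)$ phases. Choose $k=\lceil2/\gamma\rceil$, and then choose $\eta$ so small that $Q_*\le m^{\gamma/3}$. Cut the algorithm off at a large constant multiple of its work and depth bounds. By Markov's inequality, it still succeeds with constant probability. Its output can be checked directly, so $O(\log m)$ independent parallel copies give high probability. ∎

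**Proof of Theorem 1.** If $\epsilon<1/m$, Dijkstra's algorithm meets both bounds. Otherwise, the Klein–Subramanian reduction used in [1, §2.4], followed by rounding, lets us assume polynomially bounded positive integer weights.

We follow the reduction of Becker et al. [18]. Let $v_0$ be the source and $d(v)$ the distance from it. Maintain a set $A$ of unfinished vertices, initially $V\setminus\{v_0\}$.

Apply Theorem 2 with accuracy $\epsilon/4$ to $b=\sum_{v\in A}(\mathbf 1_v-\mathbf 1_{v_0})$. Shift the potential so that $\phi(v_0)=0$. Tool D gives a tree $T$ whose distances $d_T$ from $v_0$ satisfy
$$\sum_{v\in A}\big(d_T(v)-\phi(v)\big)\le\frac\epsilon4\sum_{v\in A}d(v).$$
Every term is nonnegative, since $\phi(v)\le d(v)\le d_T(v)$.

Remove from $A$ each $v$ with $d_T(v)\le(1+\epsilon)\phi(v)$. Every remaining $v$ has $d_T(v)-\phi(v)>\frac\epsilon2d(v)$. So $\sum_{v\in A}d(v)$ at least halves, and $A$ is empty after $O(\log m)$ rounds.

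Let $\hat d(v)$ be the least value of $d_T(v)$ over all rounds, and give $v$ its parent $v'$ from a tree attaining it. Then $\hat d(v)\ge\hat d(v')+w_{vv'}$. These parent edges therefore form a tree in which every $v$ is at distance at most $\hat d(v)\le(1+\epsilon)d(v)$ from $v_0$. Using Theorem 2 with $\gamma/2$ absorbs the logarithmic factors. ∎
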